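# Mass equidistribution for Saito–Kurokawa lifts of large prime level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the Saito–Kurokawa lift of a newform of prime level $N$, of fixed even weight $k\ge4$. We prove that the $L^2$-mass of $F$, pushed forward to $\mathrm{Sp}_4(\mathbb Z)\backslash\mathbb H_2$, equidistributes as $N\to\infty$. The result is unconditional. For the proof, we write the relevant shifted convolution sums as bilinear forms whose kernels are divisor sums of a quadratic polynomial. We bound these forms by the large sieve and by estimates for a twisted Hooley function.

## 1 Introduction

The distribution of the mass of Hecke eigenforms is a basic question in the analytic theory of automorphic forms. For holomorphic eigenforms on $\mathrm{SL}_2(\mathbb Z)$ of growing weight, equidistribution was proved by Holowinsky and Soundararajan [HS]. Kowalski, Michel and VanderKam [KMV] conjectured a counterpart in which the level grows and the mass is pushed forward to level one. Nelson [Ne] proved it for squarefree levels, and Nelson, Pitale and Saha [NPS] for all levels.

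Siegel cusp forms are harder, because there is no triple product formula and the Fourier coefficients are not multiplicative. The weight aspect conjecture is due to Cogdell and Luo [CL]. Jääsaari, Lester and Saha [JLS] proved it for Saito–Kurokawa lifts of level one under the Generalized Riemann Hypothesis (GRH). For lifts on hyperbolic $4$-manifolds, see [FS]. We know of no published level aspect result for Siegel cusp forms of degree two. Here we settle the level aspect problem for Saito–Kurokawa lifts of prime level.

Let $\Gamma=\mathrm{Sp}_4(\mathbb Z)$, let $\Gamma_0(N)$ be the Siegel congruence subgroup, and put $d\mu=(\det Y)^{-3}dX\,dY$.

**Theorem 1.1.** *Fix an even integer $k\ge4$. Let $N\to\infty$ through primes, and for each $N$ let $F\in S_k(\Gamma_0(N))$ be the Saito–Kurokawa lift of a newform of weight $2k-2$ and level $N$. Then for every bounded continuous function $\varphi$ on $\Gamma\backslash\mathbb H_2$,*
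$$\frac{\int_{\Gamma_0(N)\backslash\mathbb H_2}\varphi\,|F|^2(\det Y)^k\,d\mu}{\int_{\Gamma_0(N)\backslash\mathbb H_2}|F|^2(\det Y)^k\,d\mu}\longrightarrow\frac1{\mathrm{vol}(\Gamma\backslash\mathbb H_2)}\int_{\Gamma\backslash\mathbb H_2}\varphi\,d\mu .$$

**Remark 1.2.** There is no exceptional set of newforms, and for central $L$-values we need only the convexity bound. We do not obtain a rate of convergence, and we do not treat composite levels or eigenforms that are not lifts.

We now describe the proof. As in [Ne] and [JLS], unfolding leads to sums
$$\sum_{T\asymp N}a(T)\overline{a(T+NH)},$$
where $H$ is a fixed half-integral matrix and the normalized coefficients $a(T)$ have bounded mean square. We must show that these sums are $o(N^3)$. For a lift, $a(T)$ is essentially a function $c(D)$ of $D=4\det T$. So the sum is a bilinear form in $c(D)$ and $c(D')$, whose kernel counts lattice points on a conic. This kernel is a combination of coefficients of dihedral cusp forms and of Eisenstein series, evaluated at a quadratic polynomial $Q\ll N^2$.

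The dihedral coefficients are small on average, by the argument of Elliott, Moreno and Shahidi [EMS]. The Eisenstein coefficients are sums over divisors of $Q$, which we split as in Hooley's work [Ho]. Divisors slightly smaller than $N$ are treated by the large sieve. For divisors close to $N$ we prove a uniform variant of a theorem of de la Bretèche and Tenenbaum [BT].

The closest earlier work is [JLS]. There one takes absolute values of the coefficients and uses GRH to bound a fractional moment of central $L$-values. Our saving comes from the kernel instead. We also avoid singular $H$, including $H=0$: a $\Gamma$-invariant measure whose nonsingular Fourier coefficients vanish turns out to be harmonic.

### 1.1 Notation

Let $\Lambda$ be the lattice of half-integral symmetric $2\times2$ matrices and $\mathcal P$ the cone of positive definite matrices. Put $D(T)=4\det T$ and $\mathbf e(x)=e^{2\pi ix}$. We write $s\mid T$ if $T\in s\Lambda$. The arithmetic functions $\tau,\omega,\Omega$ have their usual meaning, and $\Gamma_0^{(1)}(N)$ is the usual subgroup of $\mathrm{SL}_2(\mathbb Z)$. Petersson norms are not divided by volumes.

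Throughout, $N$ is a large prime and
$$L=\log N,\qquad \mathcal L=\log\log N,\qquad B=L^{1/200},\qquad \delta=1/100 .$$
We write $X\preccurlyeq Y$ for $X\ll\mathcal L^{O(1)}Y$. Implied constants may depend on $k$, $H$, $\varepsilon$ and on fixed characters and test functions, but not on $N$ or $F$.

## 2 Saito–Kurokawa lifts of prime level

In this section we express the mass of $F$ through Fourier coefficients and show that it does not escape to infinity.

### 2.1 Definitions and basic properties

Let $f$ be a newform of weight $2k-2$ on $\Gamma_0^{(1)}(N)$, with normalized eigenvalues $|\lambda(n)|\le\tau(n)$. Let $h=\sum c_h(D)\mathbf e(D\tau)$ be the corresponding newform in Kohnen's plus space of weight $k-\frac12$ and level $4N$. The lift of $f$ is
$$F(Z)=\sum_{T\in\Lambda\cap\mathcal P}A(T)\,\mathbf e(\operatorname{tr}TZ),\qquad A(T)=\sum_{s\mid T,\ N\nmid s}s^{k-1}c_h(D(T)/s^2).$$
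We scale $F$ to have Petersson norm $1$, and denote its Fourier–Jacobi coefficients by $\phi_m$. We use three known facts.

**(F1)** $F$ is an eigenform of the Hecke operators at all $p\ne N$. Up to scalars, it is the only element of $S_k(\Gamma_0(N))$ with its eigenvalues [Ib, Sc, AB].

**(F2)** Write $\|\phi_m\|^2=b(m)m^{k-1}\|\phi_1\|^2$. If $N\nmid m$, then
$$b(m)=\sum_{uv=m}\frac{\lambda(v)}{\sqrt v}\prod_{p\mid u}\Big(1+\frac1p\Big).$$
This is the formula of Kohnen and Skoruppa [KS], which is unchanged for $m$ prime to the level; see [AB].

**(F3)** If $-D_0$ is a fundamental discriminant, then by [Ko] and [BM]
$$\frac{|c_h(D_0)|^2}{\langle h,h\rangle}\ll D_0^{k-3/2}\,\frac{L(\frac12,f\otimes\chi_{-D_0})}{\langle f,f\rangle}.$$

### 2.2 The expansion at all cusps

Put $\mathbf F=(F|_k\gamma)_{\gamma\in\Gamma_0(N)\backslash\Gamma}$ and $d\mu_F=\|\mathbf F\|^2(\det Y)^kd\mu$. Then $\mu_F$ is a $\Gamma$-invariant measure on $\mathbb H_2$. It induces the probability measure on $\Gamma\backslash\mathbb H_2$ that appears in Theorem 1.1. Write
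$$\mathbf F(Z)=N^{-3/2}\sum_{T\in\Lambda\cap\mathcal P}\mathbf a(T)\,D(T/N)^{k/2-3/4}\,\mathbf e(\operatorname{tr}TZ/N).$$
For $H\in\Lambda$ and $\varphi\in C_c(\mathcal P)$ we obtain
$$\int_{X\bmod1}\varphi(Y)\,\mathbf e(\operatorname{tr}HX)\,d\mu_F=N^{-3}\sum_T\langle\mathbf a(T),\mathbf a(T+NH)\rangle\,W_{H,\varphi}(T/N),\tag{2.1}$$
where
$$W_{H,\varphi}(T)=\big(D(T)D(T+H)\big)^{k/2-3/4}\int_{\mathcal P}\varphi(Y)e^{-2\pi\operatorname{tr}(2T+H)Y}(\det Y)^{k-3}dY .$$
Let $\varpi(D)=2$ if $N\mid D$, and $\varpi(D)=1$ otherwise. Define
$$c(D)=\varpi(D)^{1/2}N^{3/2}c_h(D)D^{3/4-k/2},\qquad a(T)=\sum_{s\mid T}s^{1/2}c(D(T)/s^2),$$
with $c(x)=0$ unless $x$ is a positive integer.

**Lemma 2.1.** *For $T\notin N\Lambda$ we have $\mathbf a(T)=a(T)\mathbf u(T)$, where $\mathbf u(T)$ is a unit vector depending only on $T$ modulo $N\Lambda$.*

*Proof.* The bottom two rows of $\gamma$ identify $\Gamma_0(N)\backslash\Gamma$ with the set of Lagrangian planes in $\mathbb F_N^4$. The translations $Z\mapsto Z+S$ have the following orbits on this set:

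- one free orbit, consisting of the planes $(1\ \ S)$;
- for each line $\langle v\rangle\subset\mathbb F_N^2$, one orbit of size $N$ with stabilizer $\{S:vS\,{}^t\!v=0\}$;
- one fixed point.

The vector $\mathbf a(T)$ transforms by the character $\mathbf e(\operatorname{tr}TS/N)$. If $T$ has rank $2$ modulo $N$, it is therefore supported on the free orbit. If $T$ has rank $1$, it is supported on the free orbit and one orbit of size $N$.

By (F1), $F$ is an eigenform of the Fricke involution. So the component of $\mathbf F$ at $(1\ \ S)$ is $\pm N^{-k}F((Z+S)/N)$. This proves the lemma when $N\nmid D(T)$.

Call two planes adjacent if they meet in a line. This gives a strongly regular graph with eigenvalues $N(N+1)$, $N-1$ and $-N-1$. Its adjacency operator is a double coset operator at $N$, so by (F1) it acts on $\mathbf F$ by a scalar $\theta$. If $\theta=N(N+1)$, all components of $\mathbf F$ agree, which forces $A(T)=0$ for $T\notin N\Lambda$. This is impossible, so $\theta+1=\pm N$.

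Let $T$ have rank $1$ modulo $N$, and let $x$ be the component of $\mathbf a(T)$ at $(1\ \ 0)$. This plane has one neighbour in each orbit of size $N$. Let $y$ be the component at the neighbour in the orbit attached to $T$. The other neighbours are the planes $(1\ \ S)$ with $S$ of rank $1$, and $\sum_{\operatorname{rank}S=1}\mathbf e(\operatorname{tr}TS/N)=-1$. Thus $y=(\theta+1)x$, and $\|\mathbf a(T)\|^2=2N^3|x|^2$. This accounts for the factor $\varpi$. ∎

### 2.3 Non-escape of mass

Put $t(Z)=\det Y/Y_{11}$, and let $\Gamma^J\subset\Gamma$ be the Klingen parabolic subgroup that preserves $t$.

**Proposition 2.2.**

1. *We have $\|\phi_1\|^2\ll N^{-2}$.*
2. *For $R>0$ we have $\mu_F(\Gamma^J\backslash\{t>R\})\ll R^{-2}$.*
3. *For $0<\sigma\le1\le R$,*
$$\sum_{\sigma\le T/N\le R}\|\mathbf a(T)\|^2\ll R^4\sigma^{-1/2}N^3 .$$
*The terms with $T\in N\Lambda$ contribute $\ll R^4\sigma^{-1/2}N^2$.*

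*Proof.* Apply the Rankin–Selberg method to the theta decomposition of $\phi_m$. It shows that, up to a factor independent of $m$, $b(m)$ is the mean value over $D$ of $D^{3/2-k}\sum|A(T)|^2$. The sum is over $T=\left(\begin{smallmatrix}n&r/2\\r/2&m\end{smallmatrix}\right)$ with $D(T)=D$ and $r$ modulo $2m$.

The coefficient $A(T)$ is unchanged when a power of $N$ is moved from $m$ to $n$. Also, an integer has at most $2N^{\lfloor j/2\rfloor}$ square roots modulo $N^j$. Hence $b(N^jm)\le2N^{\lfloor j/2\rfloor}b(m)$ for $N\nmid m$. With (F2) we get
$$\sum_{m\le x}b(m)\ll x,\qquad\sum_{m\le x,\ N\mid m}b(m)\ll\frac xN,\qquad\liminf_{x\to\infty}\frac1x\sum_{m\le x}b(m)\gg1 .$$
The last bound holds because the Euler product of $L(\frac32,f)$ is $\gg1$.

The group $\Gamma^J$ has two orbits on Lagrangian planes, represented by the functions $F(Z)$ and $N^{-k}F(Z/N)$. Up to an absolute constant, the mass in part 2 is therefore $I(R)+I(R/N)$, where
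$$I(R)=\sum_m\|\phi_m\|^2\int_R^\infty e^{-4\pi mt}t^{k-3}dt\ll\|\phi_1\|^2R^{-2}.$$
As $R\to0$, the matching lower bound for $I(R)$ also holds.

The same mass is the integral against $\mu_F$ of $\#\{\gamma\in\Gamma^J\backslash\Gamma:t(\gamma Z)>R\}$. This counts primitive vectors of length less than $R^{-1/2}$ in a lattice of rank $4$ and covolume $1$. As $R\to0$, the count is at most an absolute constant times $R^{-2}$, plus $R^{-3/2}$ times a function of $Z$ of polynomial growth. Since $F$ is cuspidal, letting $R\to0$ gives part 1. Part 2 follows.

For part 3, take $H=0$ in (2.1). The range $T^{-1}\le Y\le2T^{-1}$ contributes a positive constant to $W_{0,1}(T)$. So the sum is $\ll N^3$ times the mass of
$$\{X\bmod1,\ \ R^{-1}\le Y\le2/\sigma\}.$$
On this set $t\ge1/R$, $Y_{11}\ge1/R$ and $|Y_{12}/Y_{11}|\ll(R/\sigma)^{1/2}$. Hence it maps to $\Gamma^J\backslash\{t\ge1/R\}$ with multiplicity $\ll R^{3/2}\sigma^{-1/2}$, and part 2 applies.

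For the last assertion, keep only the terms of $\mathbf F$ with $N\mid T_{22}$. This retains $I(R)$ and the terms of $I(R/N)$ with $N\mid m$, so it gains a factor $N^{-1}$. ∎

### 2.4 Bounds for the coefficients

Put $\eta(x)=x^{k/2-3/4}e^{-x}$. For integers $1\le s\le L$, define
$$\alpha_s(D)=c(D/s^2)\,\eta(D/N^2),\qquad\hat\alpha_s(x)=\sum_D\alpha_s(D)\mathbf e(Dx).$$
Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the set of points within $N^{-2+\delta}$ of a fraction $b/(Nr)$ with $r\le N^{2\delta}$.

**Lemma 2.3.**

1. *We have $\sum_{D\le X}|c(D)|^2\ll X+N$. In particular, $\|\alpha_s\|_2^2\ll N^2$.*
2. *If $D=D_0u^2$ with $-D_0$ fundamental, then $|c(D)|^2\ll(ND)^\varepsilon N^{1/4}D_0^{1/2}$.*
3. *We have $\int_{\mathfrak M}|\hat\alpha_s|^2\ll N^{1.36}$.*

*Proof.* Write $h(\tau)=h_0(4\tau)+h_1(4\tau)$, where $h_0,h_1$ are the theta components of $\phi_1$. The function $\mathcal H=(\operatorname{Im}\tau)^{k-1/2}(|h_0|^2+|h_1|^2)$ is $\Gamma_0^{(1)}(N)$-invariant. Its total mass is $\asymp\langle h,h\rangle\asymp\|\phi_1\|^2\ll N^{-2}$. A strip of width $1$ above height $1/X$ covers $\Gamma_0^{(1)}(N)\backslash\mathbb H$ with multiplicity $\ll1+X/N$. Parseval's identity now gives part 1.

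Part 2 follows from (F3), the convexity bound, and $\langle f,f\rangle\gg N^{1-\varepsilon}$ [HL]. For non-fundamental $D$, the Hecke relations give $|c(D_0u^2)|\ll u^\varepsilon|c(D_0)|$.

The set $\mathfrak M$ is invariant under translation by $1/N$. So the integral in part 3 splits over the classes of $D$ modulo $N$, and we may drop the factor $\varpi$. Then $|\hat\alpha_s(x)|^2\ll N^5\mathcal H(\tau_x)$, where $\tau_x=4s^2(x+i/(2\pi N^2))$.

Let $\mathcal U$ be the hyperbolic unit neighbourhood of $\{\tau_x:x\in\mathfrak M\cap[0,1]\}$. By the mean value inequality, our integral is $\ll N^3\int_{\mathcal U}\mathcal H$. The set $\mathcal U$ maps to $\Gamma_0^{(1)}(N)\backslash\mathbb H$ with multiplicity $\ll N$.

If $\tau\in\mathcal U$, then $N\tau$ has height $\asymp s^2/N$. Its real part is within $O(s^2N^{-1+\delta})$ of a fraction with denominator at most $N^{2\delta}$. So $N\tau$ is $\mathrm{SL}_2(\mathbb Z)$-equivalent to a point of height at least $N^{1-7\delta}$.

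The invariance group of $\mathcal H(\,\cdot\,/N)$ has a cusp of width $1$ and a cusp of width $N$. At the first, the mass above this height is exponentially small. At the second, only $D\le N^{7\delta+\varepsilon}$ matter, and by part 2 the mass is $\ll N^{-3}N^{1/4+11\delta}$. Our integral is therefore $\ll N^{5/4+11\delta}$. ∎

## 3 Divisors of quadratic polynomials

Throughout this section we fix an integer $d\ne0$ and finitely many sequences $(\gamma_p)$ bounded by $1$, including the constant sequence $1$. Fix $z=\exp(e^{j_0})$ with $j_0\in\mathbb Z$ and $L^{1000}\le z\le L^{3000}$. Write $n=n_{\rm sm}n_{\rm ro}$, where $n_{\rm sm}$ collects the primes $p\le z$. The symbol $\sum^\flat$ denotes a sum over squarefree integers whose prime factors lie in $(z,N]$.

### 3.1 Typical discriminants

For $1\le D\le N^3$, let $\rho(m)=\rho_D(m)$ be the number of solutions of $\ell^2\equiv4dD\pmod m$. Always $\rho(p^\nu)\le4p^{\lfloor\nu/2\rfloor}$, and $\rho(p^\nu)\le2$ if $p\nmid2dD$. Hence
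$$\sum_{m\le N^2}\rho(m)\,y^{\omega(m)}/m\preccurlyeq L^{2y}\qquad(y=1,2).\tag{3.1}$$
Let $-D_0$ be the discriminant of $\mathbb Q(\sqrt{-D})$. Call $D$ *typical* if
$$\Big|\sum_{p\le x}\gamma'_p\,\chi_{-D_0}(p)\Big|\le3x^{0.999}\qquad(z\le x\le N^3)$$
for each of the sequences $\gamma'_p=\gamma_p$ and $\gamma'_p=\gamma_p\big(\frac{-d}p\big)$. For typical $D$, the integer $4dD$ is not a square, and
$$\sum_{p\le x}\gamma_p\rho(p)=\sum_{p\le x}\gamma_p+O(x^{0.999})\qquad(z\le x\le N^3).\tag{3.2}$$

**Lemma 3.1.** *The atypical $D$ involve only $O(N^{0.03})$ values of $D_0$. Consequently, for $X\ll N^2$,*
$$\sum_{D\le X\text{ atypical}}|c(D)|^2\ll N^{0.29}X^{1/2}.$$

*Proof.* Fix $x$, and let $j$ be least with $x^j\ge N^6$. Then $x^j\le N^9$ and $j!\le L^j\le x^{j/1000}$. By the large sieve, the $2j$-th powers of the absolute values of the character sums add up, over all $D_0$, to $O(j!\,x^{2j})$. So only $O(N^{0.027})$ of these sums exceed $x^{0.999}$. It suffices to test $O(N^{0.003})$ values of $x$. The second assertion follows from Lemma 2.3(2). ∎

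**Lemma 3.2.** *Let $D$ be typical and $x\le N^2$. Then $\sum_{m\le x}\rho(m)\preccurlyeq x$, and the same holds with $-D$ in place of $4dD$. If also $x\ge N^{1/2}$, then*
$$\sum_{m\le x}\rho(m)(2/3)^{\Omega(m_{\rm ro})}\preccurlyeq xL^{-1/3}.$$

*Proof.* For $m$ prime to $2dD$, use (3.2) and the standard bound $\sum_{m\le x}g(m)\ll\frac x{\log x}\sum_{m\le x}\frac{g(m)}m$. This holds for multiplicative $g\ge0$ that are bounded on prime powers [HT, Theorem 01].

For the factor $u\mid(2dD)^\infty$ of $m$, we have $\sum_u\rho(u)/u\preccurlyeq1$. The terms with $u>\sqrt x$ contribute $O(x^{-1/8}N^\varepsilon)$ to this last sum. ∎

### 3.2 Sieve bounds

Call a function $\Phi\ge0$ *admissible* if
$$\Phi(mn)\le\min(A_0^{\Omega(m)},A_0m^{1/1000})\,\Phi(n)$$
for coprime $m,n$ and some fixed $A_0$. Let $D\ll N^2$ with $4dD$ not a square. Let $I$ be an interval of integers of size $O(N)$, with $|I|\ge N/L$. Henriot's uniform version of the Nair–Tenenbaum theorem [He, Theorem 5] gives
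$$\sum_{\ell\in I}\Phi(|\ell^2-4dD|)\ll|I|\prod_{2<p\le N}\Big(1-\frac{\rho(p)}p\Big)\sum_{n\le N}\frac{\Phi(n)\rho(n)}n .$$
The primes $p\le z$ and the higher prime powers contribute a factor $\preccurlyeq1$. So for typical $D$,
$$\sum_{\ell\in I}\Phi(|\ell^2-4dD|)\preccurlyeq\frac{|I|}L\sum_n{}^\flat\,\frac{\Phi(n)\rho(n)}n.\tag{3.3}$$

Fix $C_0>0$. Let $\mathcal S$ be the set of products $gmm'$ with $g=g_{\rm sm}$ and $NL^{-C_0}\le m,m'\le NB^2$. The next lemma follows Hooley [Ho].

**Lemma 3.3.** *For typical $D\ll N^2$, the number of $\ell\ll N$ with $\ell^2-4dD\in\mathcal S$ is $\preccurlyeq NL^{-1/20}$.*

*Proof.* Put $Q=\ell^2-4dD$, and apply (3.3) to $\Phi(n)=(4/3)^{\Omega(n_{\rm ro})}$. The number of $\ell$ with $\Omega(Q_{\rm ro})\ge\frac43\mathcal L$ is $\preccurlyeq NL^{\frac13-\frac43\log\frac43}$. This exponent is less than $-\frac1{20}$.

For the remaining $\ell$, we may suppose that $\Omega(m_{\rm ro})\le\frac23\mathcal L$. By Lemma 3.2, their number is
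$$\ll\sum_m\rho(m)\Big(\frac Nm+1\Big)\Big(\frac23\Big)^{\Omega(m_{\rm ro})-\frac23\mathcal L}\preccurlyeq NB^2L^{-\frac13+\frac23\log\frac32}\le NL^{-0.053}.\qquad∎$$

### 3.3 A twisted Hooley function

Let $\chi$ be a Dirichlet character whose values at primes form one of our sequences, and let $w\in C_c^\infty(\mathbb R)$. Assume that $\chi$ is non-principal or that $\int w=0$. Put
$$\nabla(n)=\sup_{u\in\mathbb R}\Big|\sum_{m\mid n}\chi(m)w(u-\log m)\Big|.$$
Then $\nabla(mn)\le\tau(m)\nabla(n)$ for coprime $m,n$. The next proposition is a variant of [BT, Theorem 1.1]. Its proof adapts the moment iteration of Maier and Tenenbaum (see [HT]).

**Proposition 3.4.** *For typical $D$ we have $\sum^\flat_n\nabla(n)^2\rho(n)/n\ll L^{1+\varepsilon}$.*

*Proof.* Divide the primes into blocks $e^{j-1}<\log p\le e^j$, for $j_0<j\le\lceil\mathcal L\rceil$. Let $\delta_\psi$ be $1$ if $\psi$ is principal and $0$ otherwise. Put $X=e^j$. By (3.2) and the prime number theorem, for $\psi\in\{1,\chi\}$,
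$$\sum_{p\text{ in block }j}\frac{\rho(p)\psi(p)}p\,g(\log p)=\delta_\psi\int_{X/e}^Xg(x)\frac{dx}x+O\big(X^{-10}(\|g\|_\infty+\|g'\|_\infty)\big).\tag{3.4}$$

Form a random multiset of primes, in which each $p$ occurs independently with Poisson multiplicity of mean $\rho(p)/p$. Equivalently, from each block we draw a Poisson number of independent primes, with law proportional to $\rho(p)/p$. This number has mean $1+O(X^{-10})$.

Start with $\xi=w$, and for each prime drawn replace $\xi(u)$ by $\xi(u)+\chi(p)\xi(u-\log p)$. The sum in the proposition is $\ll L\,\mathbb E\|\xi\|_\infty^2$. For any integer $r\ge2$ we have $\|\xi\|_\infty\ll\|\xi\|_{2r}+\|\xi'\|_{2r}$. Since $w'$ satisfies the same hypothesis as $w$, it is enough to prove
$$\mathbb E\|\xi\|_{2r}^2\ll_rL^{O(1/r)}.$$

If $\chi$ is principal, let $\tilde\xi$ be the compactly supported primitive of $\xi$. While block $j$ is being drawn, and $\nu$ primes have been drawn in all, put
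$$E^2=X^{-1}\|\xi\|_2^2+\delta_\chi X^{-2}\|\tilde\xi\|_2^2+X^{-10}4^\nu .$$
Each new prime at most doubles $E$.

We claim that $\mathbb EE^2\ll1$ at the start of the block. For the primes in the earlier blocks, (3.4) gives
$$\mathbb E\prod|1+\chi(p)p^{-it}|^2=\exp\sum_p\frac{\rho(p)}p\big(1+2\operatorname{Re}\chi(p)p^{-it}\big)\ll X(2+|t|)^{O(1)}\big(1+\delta_\chi\min(X,|t|^{-1})\big)^2 .$$
Here the blocks with $e^i\le|t|$ are bounded trivially. When $\delta_\chi=1$ we have $\hat w(0)=0$. So Plancherel's theorem gives $\mathbb E\|\xi\|_2^2\ll X$ and $\mathbb E\|\tilde\xi\|_2^2\ll X^2$. Also $\mathbb E\,4^\nu\ll X^3$, which proves the claim.

Now fix $\xi$, draw one prime $p$ from block $j$, and put $y(u)=\chi(p)\xi(u-\log p)$. By (3.4) we have $\mathbb E|y(u)|^2\ll E^2$, uniformly in $u$. We also have $|\mathbb Ey(u)|\ll E$. For principal $\chi$, this follows by integrating by parts and using $\|\tilde\xi\|_\infty^2\le\|\tilde\xi\|_2^2+\|\xi\|_2^2$. The elementary inequality
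$$|x+y|^{2r}\le|x|^{2r}+2r|x|^{2r-2}\operatorname{Re}(\bar xy)+C_r|x|^{2r-2}|y|^2+2|y|^{2r}$$
then yields
$$\mathbb E\|\xi+y\|_{2r}^{2r}\le3\|\xi\|_{2r}^{2r}+O_r\Big(\int\big(E|\xi|^{2r-1}+E^2|\xi|^{2r-2}\big)\Big)\le4\|\xi\|_{2r}^{2r}+O_r(XE^{2r}).$$
In the last step we separated the set where $|\xi|\ll_rE$, and used $\|\xi\|_2^2\le XE^2$.

Iterate this over $n$ primes of the block and apply Jensen's inequality. The expected new value of $\|\xi\|_{2r}^2$ is at most
$$4^{n/r}\|\xi\|_{2r}^2+O_r(4^nX^{1/r}E^2).$$
Let $G_j$ be the expectation of $\|\xi\|_{2r}^2$ after block $j$. Averaging over $n$ and $\xi$ gives $G_j\le e^{O(1/r)}G_{j-1}+O_r(e^{j/r})$. The required bound follows. ∎

## 4 Shifted convolution sums

Throughout this section we fix $H\in\Lambda$ with $d=D(H)\ne0$.

### 4.1 Two bilinear estimates

For integers $D\equiv D'\pmod N$, put
$$\ell=\frac{D'-D}N-Nd,\qquad Q=\ell^2-4dD=(\ell+2Nd)^2-4dD'.\tag{4.1}$$
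Let $V_1,V_2$ be smooth functions supported in a fixed compact subset of $(0,\infty)$, with $V_i^{(j)}\ll_jL^j$. For $s,s'\le L$ and a kernel $\kappa$, define
$$S(\kappa)=\sum_{D\equiv D'\ (N)}\alpha_s(D)\overline{\alpha_{s'}(D')}\,V_1(D/N^2)V_2(D'/N^2)\,\kappa(D,D').$$

**Lemma 4.1.** *Suppose that $|\kappa|\le\Phi(Q)\ll N^\varepsilon$. Suppose also that $\sum_{\ell\ll N}\Phi(\ell^2-4dD)\le\Theta$ for every typical $D\asymp N^2$. Then $S(\kappa)\ll\Theta N^2+N^{2.3}$.*

*Proof.* Use $2|\alpha_s\alpha_{s'}|\le|\alpha_s|^2+|\alpha_{s'}|^2$ and the two expressions for $Q$ in (4.1). Then apply Lemmas 2.3(1) and 3.1. ∎

Call $\kappa$ *periodic* if $\kappa=\sum_{m\le N/B}\kappa_m$ and there is an integer $q_1\preccurlyeq1$ such that:

- $\kappa_m\ll1$, and $\kappa_m=0$ unless $m\mid Q$;
- $\kappa_m$ is unchanged when $D$ or $D'$ is shifted by $Nq_1m$.

**Lemma 4.2.** *If $\kappa$ is periodic, then $S(\kappa)\preccurlyeq N^3/B$.*

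*Proof.* Fix a class $r$ modulo $N$ and write $D=r+Nj$. Put $\gamma(j)=\alpha_s(D)V_1(D/N^2)$, which is supported in an interval of length $O(N)$. Write $\rho_j$ for $\rho_{r+Nj}$, and define
$$\gamma_m(a)=m\sum_{j\equiv a\ (q_1m)}\gamma(j),\qquad\|g\|_m^2=\frac1m\sum_{a\bmod q_1m}\rho_a(m)|g(a)|^2 .$$
View $\kappa_m$ as a matrix on $\mathbb Z/q_1m$. By (4.1), its absolute row and column sums at $a$ are $\ll q_1\rho_a(m)$. By Cauchy–Schwarz and symmetry, it suffices to prove
$$\sum_r\sum_{m\le N/B}m^{-1}\|\gamma_m\|_m^2\preccurlyeq N^3/B .$$
We have the trivial bound
$$\|\gamma_m\|_m^2\ll N\sum_j\rho_j(m)|\gamma(j)|^2.\tag{4.2}$$

Discard those $m$ for which $m_{\rm ro}$ is not squarefree, or $\omega(m)>100\mathcal L$, or $m_{\rm sm}>N^\delta$. For every $D\asymp N^2$, these $m$ contribute $O(1/L)$ to $\sum\rho_D(m)/m$. In the first case this follows from (3.1) and $\sum_{p>z,\,\nu\ge2}\rho(p^\nu)p^{-\nu}\ll L/z$. In the second it follows from (3.1) with $y=2$. In the third it follows from Rankin's trick with exponent $1/\log z$. So (4.2) disposes of them.

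Write each remaining $m$ as $m_0p_1\cdots p_\nu$, with $m_0=m_{\rm sm}$ and $z<p_1<\dots<p_\nu$. Then $\gamma_m$ is the sum of $\gamma_{m_0}$ and $\nu\le100\mathcal L$ differences $\gamma_{np}-\gamma_n$, where $n=m_0p_1\cdots p_{i-1}$ and $p=p_i$.

For $z<p<N$, the mean of $\rho_a(p)$ over $a$ is $1$. So the norm $\|\cdot\|_m$ of such a difference equals its norm $\|\cdot\|_{np}$, and $\|\gamma_{m_0}\|_m=\|\gamma_{m_0}\|_{m_0}$. Since $\rho_a(p)\le2$, Parseval's identity gives
$$\|\gamma_{np}-\gamma_n\|_{np}^2\le2n\sum_{a\bmod q_1n}\rho_a(n)\sum_{b=1}^{p-1}\Big|\sum_{j\equiv a\ (q_1n)}\gamma(j)\mathbf e(bj/p)\Big|^2 .$$

For any sequence $(x_j)$ of length $M$ and any $P\ge10$,
$$\sum_{p\le2P}\sum_{b=1}^{p-1}\Big|\sum_jx_j\mathbf e(bj/p)\Big|^2\ll\Big(MP^{1/2}+\frac{P^2\log\log P}{\log P}\Big)\sum_j|x_j|^2 .$$
For $M\le P^{3/2}$ this is Wolke's inequality [Wo]. For larger $M$ it follows from the usual large sieve. We apply it with $M\ll N/n$.

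The weight $1/m$, summed over the cofactor $m/(np)$, is $\ll(1+\log\frac N{Bnp})/(np)$. So the differences with $P<p\le2P$ contribute
$$\preccurlyeq\sum_j|\gamma(j)|^2\sum_{n\le N/(BP)}\rho_j(n)\Big(1+\log\frac N{BnP}\Big)\Big(\frac N{nP^{1/2}}+\frac P{\log P}\Big).$$
If $r+Nj$ is typical, then by (3.1) and Lemma 3.2 the inner sum is
$$\preccurlyeq NL^3P^{-1/2}+\frac N{B\log P}.$$
Otherwise it is $O(N^{1+\varepsilon})$. We sum over dyadic $P\ge z$ and over $r$. By Lemmas 2.3(1) and 3.1, the total is $\preccurlyeq N^3/B$.

It remains to bound $L\sum_r\sum_{m_0\le N^\delta}m_0^{-1}\|\gamma_{m_0}\|_{m_0}^2$. Write $\alpha_s=\alpha'+\alpha''$, where the Fourier transforms of $\alpha'$ and $\alpha''$ are supported on $\mathfrak M$ and on its complement respectively. By (4.2) and Lemma 2.3(3), the part $\alpha'$ contributes $O(N^{2.4})$.

For $\alpha''$, each value of $\gamma_{m_0}$ is a combination of the sums
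$$\sum_D\alpha''(D)V_1(D/N^2)\,\mathbf e\Big(\frac{bD}{Nq_1m_0}\Big).$$
These are $O(N^{-100})$. Indeed $q_1m_0\le N^{2\delta}$, and the Fourier transform of $V_1(D/N^2)$ is negligible beyond distance $N^{-2+\delta}$ from $0$. ∎

### 4.2 Cancellation for nonsingular shifts

**Proposition 4.3.** *Let $W$ be continuous, with compact support in $\{T:T\in\mathcal P,\ T+H\in\mathcal P\}$. Then*
$$\sum_{T\in\Lambda\setminus N\Lambda}a(T)\overline{a(T+NH)}\,W(T/N)=o(N^3).$$

*Proof.* **Step 1: coordinates.** Let $\langle\ ,\ \rangle$ be the bilinear form with $\langle T,T\rangle=2D(T)$. For $D=D(T)$ and $D'=D(T+NH)$, the quantities in (4.1) are
$$\ell=\langle T,H\rangle,\qquad Q=-4d\,D(T^\perp),$$
where $T^\perp$ is the projection of $T$ to $H^\perp$.

Let $K=\mathbb Q[x]/(x^2+d)$, with maximal order $O$ and involution $\iota$. Identify $H^\perp$ with $K$ so that the projection $\pi$ satisfies
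$$\pi(\Lambda)\subset O,\qquad\operatorname{Nm}\pi(T)=\nu Q$$
for a fixed positive integer $\nu$. If $d<0$, choose the sign so that $\pi(\mathcal P)$ is totally positive. Fix a positive multiple $q$ of $4d\nu$ with $qO\subset\pi(\Lambda\cap H^\perp)$.

By Lemma 2.1 and Proposition 2.2(3), we may approximate $W$ uniformly on compact sets. So we may replace $W(T/N)$ by $V_1(D/N^2)V_2(D'/N^2)\,\vartheta(\pi(T))$. Here the $V_i$ are smooth with small support, and $\vartheta$ is as follows.

- (a) If $d>0$, then $\vartheta(\beta)=(\beta/|\beta|)^j$.
- (b) If $K$ is a real quadratic field, let $U$ be the group of totally positive units congruent to $1$ modulo $q$. It acts on $\Lambda$, fixing $H$ and preserving $D$, and so it preserves $a$. We periodize $W$ and sum over $T$ modulo $U$. Then $\vartheta(\beta)=(\beta/\beta^\iota)^{it}$ is a character that is trivial on $U$.
- (c) If $K=\mathbb Q\times\mathbb Q$, then $\vartheta(\beta_1,\beta_2)=w(\log(N/\beta_1))$ with $w\in C_c^\infty(\mathbb R)$.

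In cases (b) and (c), only totally positive $\beta$ occur.

In cases (a) and (b), there are finitely many Hecke characters $\psi$ of $K$ modulo $q$ with infinity type $\vartheta$. Put $\lambda_\psi(n)=\sum_{\operatorname{Nm}\mathfrak n=n}\psi(\mathfrak n)$. As the sequences of Section 3 we take $1$, the Dirichlet characters modulo $q$, and the sequences $\frac12|\lambda_\psi(p)|$.

**Step 2: the content.** We truncate the sum defining $a(T)$ at $s\le E$. Let $\mathcal C\subset\mathcal P$ be compact. By Cauchy–Schwarz, the squares of the omitted parts, summed over $T\in N\mathcal C$, total at most
$$\sum_{s>E}s\,\tau(s)\sum_{T\in(N/s)\mathcal C}\tau(\operatorname{cont}T)\,|c(D(T))|^2 .$$
Count the $T$ of given discriminant by their first diagonal entry and their off-diagonal entry. By Lemma 3.2, their total weight is $\preccurlyeq N/s$ if $D(T)$ is typical. It is always $O(N^{1+\varepsilon}/s)$. Lemma 2.3 gives
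$$\sum_{D\le X}|c(D)|^2\ll\min(X+N,\ N^{1/4+\varepsilon}X^{3/2}).$$
With Lemma 3.1, the total is $\preccurlyeq N^3E^{-1/2}+N^{2.8}$. This is $o(N^3)$ when $E$ is a large fixed power of $\mathcal L$.

By Lemma 2.3(2), we may also restore the $O(1)$ terms with $T\in N\Lambda$ and delete the $O(N)$ terms with $Q=0$. After absorbing $1/\eta$ into the $V_i$, we are left with
$$\sum_{s,s'\le E}(ss')^{1/2}S(\kappa).$$
Here $\kappa(D,D')$ is the sum of $\vartheta(\pi(T))$ over those $T$ with the given $D$ and $D'$ that satisfy $s\mid T$ and $s'\mid T+NH$. It vanishes unless $Q>0$.

Let $s_0=\operatorname{lcm}(s,s')$. The two divisibility conditions define either a coset of $s_0\Lambda$ or the empty set, and they imply $\pi(T)\in s_0O$. Thus $\beta=\pi(T)/s_0$ runs over the elements of norm $\nu Q/s_0^2$ in a union of classes of $O/qO$. This union depends only on $\ell$ modulo $2ds_0$.

**Step 3: small values of $Q$.** If $d<0$, then $Q\asymp N^2$. Suppose that $d>0$. Then $\kappa\ll\tau(Q_{\rm sm})r_K(Q_{\rm ro})$, where $r_K$ counts ideals of given norm.

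For fixed $D$, the condition $0<Q\ll\sigma N^2$ confines $\ell$ to two intervals of length $O(\sigma N)$. By (3.3) and Lemma 4.1, this range contributes $\preccurlyeq\sigma N^3$. We take $\sigma^{-1}$ to be a fixed power of $\mathcal L$, so large that the sum of these contributions over $s,s'$ is $o(N^3)$.

Now apply smooth partitions of unity of mesh $\sigma$ to $V_1$ and $V_2$. We may then assume that $Q\ge\sigma N^2$ on the support of $V_1V_2$. There are $\preccurlyeq1$ pieces, so it suffices to prove $S(\kappa)\preccurlyeq N^3/B$ for each.

**Step 4: decomposition of the kernel.** Write $\nu Q/s_0^2=g'n$ with $g'\mid q^\infty$ and $(n,q)=1$. Then $Q=gn$, where $g=s_0^2g'/\nu$ is an integer.

Let $C_1$ be large. If $g'>L^{C_1}$, then $Q$ is divisible by some $p^j\asymp L^{20}$ with $p\mid q$. For each $D$, this happens for $O(NL^{-10})$ values of $\ell$. We have $\kappa\ll\tau(Q)$, and $\sum_\ell\tau(Q)^2\preccurlyeq NL^3$ by (3.3). So Cauchy–Schwarz and Lemma 4.1 dispose of these terms. There remain $\preccurlyeq1$ values of $g'$, each with $\tau(g')\preccurlyeq1$, and we fix one of them.

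In cases (a) and (b), write $(\beta)=\mathfrak{gn}$ with $\operatorname{Nm}\mathfrak g=g'$. For fixed $\mathfrak g$, the sum of $\vartheta(\beta)$ over the allowed generators is a bounded function of $\mathfrak n$. It transforms by $\vartheta$ under the ray modulo $q$, so it is a bounded combination of the characters $\psi$. Hence the kernel is a combination of the $\lambda_\psi(n)$.

If $\psi=\psi^\iota$, then $\psi=\chi'\circ\operatorname{Nm}$ for a Dirichlet character $\chi'$. In that case $\lambda_\psi(n)=\chi'(n)\sum_{m\mid n}\chi_K(m)$, where $\chi_K$ is the character of $K$.

In case (c), write $\beta=(g_1m,g_2m')$ with $g_1g_2=g'$, and expand the congruence condition in Dirichlet characters.

Up to bounded factors depending only on $\ell$ modulo $2ds_0$ and on $n$ modulo a fixed integer, there remain three kinds of kernel:

1. $\lambda_\psi(n)$ with $\psi\ne\psi^\iota$;
2. $\sum_{m\mid n}\chi_K(m)$ with $\chi_K$ non-principal;
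3. $\sum_{m\mid n}\chi(m)w(u_0-\log m)$ with $u_0=\log(N/(s_0g_1))$.

**Step 5: the first kind.** For inert $p$ we have $\lambda_\psi(p)=0$. For split $p=\mathfrak{pp}^\iota$, put $\zeta=(\psi/\psi^\iota)(\mathfrak p)$. Then
$$|\lambda_\psi(p)|=|1+\zeta|\le\tfrac12(3+\operatorname{Re}\zeta).$$
The character $\psi/\psi^\iota$ is non-trivial. So Hecke's prime ideal theorem and (3.2) give
$$\sum_{z<p\le N}|\lambda_\psi(p)|\rho(p)/p\le\tfrac34\mathcal L+O(1).$$
Apply (3.3) to $\Phi(Q)=\tau(Q_{\rm sm})|\lambda_\psi(Q_{\rm ro})|$. Lemma 4.1 then gives $S(\kappa)\preccurlyeq N^3L^{-1/4}$.

**Step 6: the second and third kinds.** Choose an even $w_0\in C_c^\infty(\mathbb R)$ with $\int w_0=1$. Put $v=\log(N/(gB))-C$, where $w$ and $w_0$ are supported in $[-C,C]$. Let $\theta(m)=\int_{-\infty}^vw_0(u-\log m)\,du$. Then
$$\sum_{m\mid n}\chi_K(m)=(1+\chi_K(n))\sum_{m\mid n}\chi_K(m)\theta(m)+\int_v^{\log n-v}\sum_{m\mid n}\chi_K(m)w_0(u-\log m)\,du,$$
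$$\sum_{m\mid n}\chi(m)w(u_0-\log m)=\sum_{m\mid n}\chi(m)w(v-\log m)+\int_v^{u_0}\sum_{m\mid n}\chi(m)w'(u-\log m)\,du .$$

In each identity, the first term on the right involves only $gm\le N/B$. It gives a periodic kernel, indexed by the divisor $gm$ of $Q$, with $q_1$ a fixed multiple of $s_0$. So Lemma 4.2 applies to it.

Each integral is over an interval of length $O(\mathcal L)$. It vanishes unless $n=mm'$ with $N/(gB)\ll m,m'\ll NB$. This forces $Q\in\mathcal S$ if $C_0$ is large enough.

Both pairs $(\chi_K,w_0)$ and $(\chi,w')$ satisfy the hypothesis of Section 3.3. So each integral is
$$\ll\mathcal L\,\tau(Q_{\rm sm})\,\nabla(Q_{\rm ro})\,\mathbf 1_{\mathcal S}(Q).$$
Let $D$ be typical. By Cauchy–Schwarz, (3.3), Proposition 3.4 and Lemma 3.3, the sum of this bound over $\ell$ is $O(NL^{-1/40+\varepsilon})$. Lemma 4.1 completes the proof. ∎

## 5 Equidistribution

### 5.1 Measures with singular Fourier support

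**Proposition 5.1.** *Let $\mu_\infty$ be a positive $\Gamma$-invariant Radon measure on $\mathbb H_2$. Suppose that*
$$\int_{X\bmod1}\varphi(Y)\,\mathbf e(\operatorname{tr}HX)\,d\mu_\infty=0$$
*for all $\varphi\in C_c(\mathcal P)$ and all $H\in\Lambda$ with $\det H\ne0$. Then $\mu_\infty$ is a multiple of $\mu$.*

*Proof.* Write $\mu_\infty=u\mu$, where $u$ is a distribution. Let $\square=\det(\partial_X)$ be the second order operator that multiplies $\mathbf e(\operatorname{tr}HX)$ by $-4\pi^2\det H$. The hypothesis says that $\square u=0$.

The operator $\square$ comes from the action of the enveloping algebra of $G=\mathrm{Sp}_4(\mathbb R)$. So its transforms ${}^g\square$ span a finite-dimensional space $\mathcal V$ and depend polynomially on $g\in G$. We have ${}^g\square\,u=0$ for $g\in\Gamma$, and $\Gamma$ is Zariski dense in $G$. Hence $\mathcal V$ annihilates $u$.

Let $\square_0\in\mathcal V$ be the average of $\square$ over the stabilizer of $Z_0=i1_2$. Define an operator $\mathcal D$ by
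$$(\mathcal D\psi)(gZ_0)=({}^g\square_0\,\psi)(gZ_0).$$
It is a combination of elements of $\mathcal V$ with smooth coefficients, so $\mathcal Du=0$. It is $G$-invariant, has order at most two and kills constants. It is therefore a multiple of the Laplacian.

This multiple is non-zero. At $Z_0$ the metric is $\operatorname{tr}(dX^2+dY^2)$, and the symbol of $\square$ is the quadratic form $\det$ in the variables dual to $X$. This form has trace $-\frac12$ with respect to the metric, and averaging over isometries preserves the trace.

By elliptic regularity, $u$ is a non-negative harmonic function. It descends to a complete manifold of finite volume that covers $\Gamma\backslash\mathbb H_2$. For compactly supported Lipschitz $\psi$, integration by parts gives
$$\int\psi^2\,|\operatorname{grad}\log(1+u)|^2\le4\int|\operatorname{grad}\psi|^2 .$$
Take $\psi$ equal to $1$ on a ball of radius $R$, with $|\operatorname{grad}\psi|\le1/R$, and let $R\to\infty$. We conclude that $u$ is constant. ∎

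### 5.2 Proof of Theorem 1.1

The part of Siegel's fundamental domain where $t\le R$ is compact. By Proposition 2.2(2), the measures $\mu_F$ are therefore tight on $\Gamma\backslash\mathbb H_2$. So it suffices to show that every weak limit satisfies the hypothesis of Proposition 5.1. In other words, we must show that (2.1) tends to $0$ when $\det H\ne0$.

Since $k\ge4$, there is $c_0>0$ such that
$$|W_{H,\varphi}(T)|^2\le W_{0,|\varphi|}(T)\,W_{0,|\varphi|}(T+H),\qquad W_{0,|\varphi|}(T)\ll(\det T)^{5/2}e^{-c_0\operatorname{tr}T}.$$
Apply Proposition 2.2(3) to dyadic ranges of the eigenvalues of $T/N$. The sum
$$N^{-3}\sum_T\|\mathbf a(T)\|^2\,W_{0,|\varphi|}(T/N)$$
is then bounded. Moreover, the terms with $T/N$ outside a large compact subset of $\mathcal P$ contribute arbitrarily little to it, uniformly in $N$.

By Cauchy–Schwarz, we may thus replace $W_{H,\varphi}$ in (2.1) by a function $W$ as in Proposition 4.3. The terms with $T\in N\Lambda$ then contribute $O(1/N)$, by Proposition 2.2(3). For all other $T$, Lemma 2.1 gives
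$$\langle\mathbf a(T),\mathbf a(T+NH)\rangle=a(T)\overline{a(T+NH)} .$$
By Proposition 4.3, these terms contribute $o(1)$. ∎
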